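# Balanced Byzantine Agreement with Adaptive Corruptions from a Bare PKI

Claude

*Autonomous unpublished manuscript*

## Abstract

A Byzantine agreement protocol for $n$ parties is *balanced* if every honest party communicates only $\mathrm{poly}(\kappa,\log n)$ bits, where $\kappa$ is the security parameter. The known balanced protocols require that corruptions stop before the execution starts. They also need either honestly generated keys or succinct arguments. Against an adaptive adversary, the best known cost per party remains the $\widetilde O(\sqrt n)$ of King and Saia.

We construct the first adaptively secure balanced protocols. They tolerate $(1/2-\epsilon)n$ corruptions and assume only injective one-way functions. Their only setup is a bulletin board on which corrupt parties may post arbitrary keys. With private channels and erasures, as used by King and Saia, we need polylogarithmically many rounds. With $O(n)$ rounds we need no erasures, and the adversary may even withdraw messages after corrupting their sender.

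Our techniques also improve the non-adaptive case. There we obtain balanced agreement over public channels from any one-way function, a bulletin board, and a common random string. Earlier solutions with a bulletin board needed SNARKs or Learning with Errors.

The main idea is that each party commits, in its public key, to the few parties it will later contact. Binding stops corrupt parties from flooding the network with requests, and hiding stops them from targeting the contacts of an honest party.

## 1 Introduction

In Byzantine agreement (BA), $n$ parties must agree on a bit although some of them are corrupt. In a large network, the relevant cost is often the load on the busiest party. Protocols based on sortition [CM19, ACD+19] have nearly linear total communication, but their selected parties must send to everyone.

King and Saia [KS11] reduced the load to $\widetilde O(\sqrt n)$ bits against an adaptive adversary. Boyle, Cohen, and Goel [BCG21] then used cryptography to reach $\widetilde O(1)$ bits, where $\widetilde O$ hides a fixed polynomial in $\kappa$ and $\log n$. One of their protocols needs a *trusted* public-key infrastructure (PKI), in which even corrupt parties' keys are generated honestly. The other works with a *bare* PKI, in which corrupt parties choose their own keys, but it needs SNARKs with linear extraction. Fernando, Gelles, and Komargodski [FGK24] replaced the SNARKs by Learning with Errors (LWE).

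All three balanced protocols entrust the decision to a small, publicly known committee. An adaptive adversary can corrupt that committee once it is chosen.

**Can balanced agreement withstand adaptive corruptions?** This line of work leaves two questions open.

- Is $\widetilde O(1)$ communication per party possible against an adaptive adversary?
- With a bare PKI, can balanced agreement be based on one-way functions, even without adaptivity?

### Our Results and Contributions

We answer both questions affirmatively. Throughout, $\epsilon\in(0,1/2)$ is an arbitrary constant, and the adversary corrupts at most $(1/2-\epsilon)n$ parties. BA is impossible with $n/2$ corruptions.

### 1.1 Adaptive Security

**Theorem 1.1 (Informal: adaptive corruptions).** *Assume injective one-way functions. With a bare PKI, private channels, and erasures, there is an adaptively secure BA protocol with $\widetilde O(1)$ bits per party and $\mathrm{polylog}(\kappa n)$ rounds.*

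The same bounds hold for broadcast (Corollary 7.4). For agreement, we use erasures only to save rounds.

**Theorem 1.2 (Informal: no erasures).** *Assume injective one-way functions. With a bare PKI and private channels, there is a BA protocol with $\widetilde O(1)$ bits per party and $O(n)$ rounds that is secure against a strongly adaptive adversary, without erasures.*

Neither theorem uses a common random string. If one is available, any one-way function suffices.

Our private channels hide the existence of a message between two honest parties, as well as its content. Theorem 1.2 cannot do without this. A strongly adaptive adversary that observes the traffic forces $\Omega(t^2)$ messages for $t$ corruptions [ACD+19].

### 1.2 Public Channels from One-Way Functions

**Theorem 1.3 (Informal: public channels).** *Assume one-way functions, a bare PKI, and a common random string of $\widetilde O(1)$ bits. Suppose corruptions occur only during setup, where they may depend on the string and the public keys. Then there is a BA protocol over public channels with $\widetilde O(1)$ bits per party and $\mathrm{polylog}(\kappa n)$ rounds.*

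The table compares these results with earlier work. Every protocol in it except that of Theorem 1.2 takes $\widetilde O(1)$ rounds.

| Protocol | Bits per party | Corruptions | Fraction | Setup | Assumption |
|---|---|---|---|---|---|
| [KS11] | $\widetilde O(\sqrt n)$ | adaptive | $1/3-\epsilon$ | none | none |
| [BCG21] | $\widetilde O(1)$ | non-adaptive | $1/3-\epsilon$ | trusted PKI | one-way functions |
| [BCG21] | $\widetilde O(1)$ | non-adaptive | $1/3-\epsilon$ | bare PKI, CRS | SNARKs, collision resistance |
| [FGK24] | $\widetilde O(1)$ | non-adaptive | $1/3-\epsilon$ | PKI, CRS | LWE |
| Theorem 1.1 | $\widetilde O(1)$ | adaptive | $1/2-\epsilon$ | bare PKI | injective one-way functions |
| Theorem 1.2 | $\widetilde O(1)$ | strongly adaptive | $1/2-\epsilon$ | bare PKI | injective one-way functions |
| Theorem 1.3 | $\widetilde O(1)$ | non-adaptive | $1/2-\epsilon$ | bare PKI, CRS | one-way functions |

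We do not know whether Theorem 1.1 holds without erasures, or when the adversary sees the traffic pattern.

### 1.3 Technical Overview

**Committed addresses.** Suppose almost all honest parties already hold the right bit. A party could learn that bit by polling a few random peers. The obstacle is flooding: corrupt parties poll everyone, and an honest party cannot afford to answer them all.

We have each party commit to its poll list in its public key. A request counts only if it opens one of these commitments to the recipient's name. There are then only $\widetilde O(n)$ valid requests in total, so few parties are overloaded. An honest poll list is hidden, so most of its entries avoid the corrupt and overloaded parties.

**Coins that outlive their dealer.** To reach almost-everywhere agreement quickly, we use the same mechanism to deposit shares of random coins with hidden holders. The dealer then erases its records. A tournament selects a few dealers, whose coins are released by gossip. Corrupting a selected dealer reveals neither its coins nor their holders. Each coin is shared only once, which avoids the cost of the repeated resharing in [KS11].

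### 1.4 Additional Related Work

**Scalable agreement.** King, Saia, Sanwalani, and Vee [KSSV06] achieve almost-everywhere agreement with polylogarithmic load against static corruptions. Without a PKI, polynomial lower bounds on the load are known for restricted classes of protocols [HKK08, GK24]. Rambaud [Ram23] obtains adaptive security with low total communication from a bare PKI. Feng, Mai, and Tang [FMT26] obtain adaptive security with $\widetilde O(\sqrt n)$ load in asynchronous networks.

**Techniques we build on.** Polling with a cap on replies appears in [KS11], and BAR Gossip [LCW+06] restricts contacts through verifiable partner selection. Hidden communication graphs with erasures are due to Chandran et al. [CCG+15]; see also [CGM+24]. Benhamouda et al. [BGG+20] store secrets with anonymous holders.

Our tournament follows [KSSV06] and uses Feige's lightest-bin rule [Fei99]. Electing secret-shared coins in place of parties is an idea of [KS11]. We also use Bracha's committees [Bra87] and Rabin's coin-based approach to agreement [Rab83].

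Section 5.2 is a variant of a protocol of Lewis-Pye [LP26]. He combined recursive phase king [BGP92] with sampling to get deterministic almost-everywhere agreement with $O(n\log n)$ bits against $(1/3-\epsilon)n$ corruptions. Extending that protocol to full agreement costs quadratic communication in [LP26].

## 2 Model

There are $n\le\mathrm{poly}(\kappa)$ parties, connected by synchronous authenticated channels. The polynomial hidden in $\widetilde O$ does not depend on the polynomial bounding $n$. The adversary is a non-uniform probabilistic polynomial-time (PPT) machine, and it chooses the inputs.

**Setup.** Each party generates its keys independently and posts one public key. The adversary sees all public keys and corrupts parties one at a time, learning their coins. It may replace corrupt parties' keys arbitrarily. The board is then frozen, and everyone can read it.

**Rounds.** Each round has three steps.

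1. Every uncorrupted party computes and sends its messages.
2. The adversary sees the messages addressed to corrupt parties. If permitted, it corrupts further parties one at a time, obtaining their states and incoming messages.
3. The adversary sends messages on behalf of corrupt parties, and all messages are delivered. Each channel preserves order.

We consider three models.

- **Model E (adaptive, with erasures).** Corruptions are allowed in every round. The adversary learns nothing about traffic between uncorrupted parties. During step 1, a party may erase data, including its outgoing messages and their addresses. Messages sent in step 1 are always delivered.
- **Model S (strongly adaptive).** Channels and corruptions are as in Model E, but nothing is erased. On corrupting a party, the adversary may withdraw the messages that party sent in the current round.
- **Model P (public channels).** The adversary sees every message in step 2, but it corrupts parties only during setup.

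**Definition 2.1 (Byzantine agreement).** Except with negligible probability, all parties that are never corrupted output the same bit (*agreement*). If they all have input $b$, that bit is $b$ (*validity*).

**Cost.** Corrupt parties may send arbitrarily many messages. As in [BCG21], a party passes incoming messages through a local filter, which may check signatures, openings, lengths, and counters. We bound both the bits that an honest party *sends* and the bits that it *keeps* after filtering. Discarded messages are not charged. Our bounds hold in every execution.

## 3 Preliminaries

**Signatures.** One-way functions give stateless, existentially unforgeable signatures [Rom90]. Each signed message names the protocol instance and the role in which it is signed. A *forgery* is a valid signature on a message that was never signed, under a key whose secret part the adversary has not obtained. Forgeries occur with negligible probability.

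**Commitments.** Injective one-way functions give non-interactive commitments that are perfectly binding and computationally hiding [GL89]. Given a common random string, any one-way function suffices, with perfect binding for all but a negligible fraction of strings [Nao91]. Either scheme can be used in Models E and S.

**Fact 3.1 (Dolev–Strong [DS83]).** *Using signatures, $D$ participants can each broadcast a bit in $O(D)$ rounds, at a cost of $\mathrm{poly}(D,\kappa,\log n)$ bits each. Unless a forgery occurs, all participants that are uncorrupted at the end obtain the same vector, and it contains their own bits correctly. This holds for any number of corruptions, in each of our models.*

**Normalizing $n$.** Let $\gamma=\epsilon/4$. We may assume that $n=2^L$ and that at most $(1/2-2\gamma)n$ parties are corrupted.

To see this, take a power of two $N\in[n/\epsilon,2n/\epsilon)$. Distribute $N$ virtual parties evenly among the real parties, each with its owner's input. At most $(1/2-\epsilon)(N+n)\le(1/2-2\gamma)N$ virtual parties are corrupted. Costs grow by a constant factor.

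**Groups.** Place the parties at the leaves of a complete binary tree. A *group* is the set of leaves below a node. The following terms refer to a point in time, called the *reference time*.

- A party is *honest* if it has not yet been corrupted.
- A group $G$ is *good* if at most $(1/2-\gamma)|G|$ of its members are corrupt.
- Given one value per member, $G$ is *$\eta$-unanimous for $x$* if at most $\eta|G|$ honest members have a value other than $x$.

A group that is good at some time was good at all earlier times. Unanimity of a fixed collection of values persists to later reference times. In a good group, $x$ is unique whenever $\eta\le\gamma/2$.

**Samplers.** For every $\delta>0$ there is a degree $D=\mathrm{poly}(1/\delta)$ with the following property. On each group $G$ there is an explicit $D$-regular multigraph whose nontrivial normalized eigenvalues have absolute value at most $\delta^{3/2}$. Such graphs are powers of constant-degree expanders [HLW06].

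Let $N(w)$ be the list of the $D$ neighbors of $w$, and let $\mu_w(S)$ be the fraction of this list that lies in $S$.

**Fact 3.2.** *For every $S\subseteq G$, all but $\delta|G|$ members $w$ satisfy $|\mu_w(S)-|S|/|G||\le\delta$.*

This holds because the eigenvalue bound gives $\sum_w(\mu_w(S)-|S|/|G|)^2\le\delta^3|G|$.

**Parameters.** We set
$$s=\lceil\log^2(\kappa n)\rceil+16,\qquad d=\lceil s/\gamma^2\rceil,\qquad M=2d+1,\qquad Q=M+\lceil 4M/\gamma\rceil .$$
Then $\mathrm{poly}(\kappa)\,e^{-\Omega(s)}$ is negligible. By Hoeffding's inequality,
$$\Pr[\mathrm{Bin}(M,1/2-\gamma/2)>d]\le e^{-\gamma^2M/2}\le e^{-s}.\tag{1}$$

## 4 Committed Addresses

### 4.1 Tickets

> **A batch of tickets for a group $G$ of size $m$**
>
> **Setup.** Each $v\in G$ samples $M$ independent uniform *addresses* $u_{v,1},\dots,u_{v,M}\in G$. It includes a commitment to each address in its public key. *Ticket* $(v,j)$ is the opening of the $j$-th commitment.
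>
> **Delivery round.** For each $j$, party $v$ sends ticket $(v,j)$ to $u_{v,j}$, with a payload of prescribed length.
>
> **Filter.** A message from $v\in G$ to $w$ is *valid* for $(v,j)$ if it has the prescribed length and opens $v$'s $j$-th commitment to $w$. Party $w$ keeps the first valid message for each pair $(v,j)$, until it has kept $Q$ messages.

Fix a sender $v$. Call $w$ *crowded* if it receives valid messages for more than $Q-M$ pairs $(v',j)$ with $v'\ne v$. An uncrowded party never rejects a ticket because of the cap. By binding, each pair is valid at only one recipient, so
$$\#\{\text{crowded members}\}\le \frac{mM}{Q-M}\le\frac{\gamma m}{4}.\tag{2}$$

Corruptions reveal tickets selectively, so we cannot simply replace all commitments by commitments to a fixed value. We analyze the following game instead.

**The address game.** A challenger commits to $M$ independent uniform addresses $u_1,\dots,u_M\in G$. The player adaptively *inspects* at most $q=\lfloor(1/2-\gamma/2)m\rfloor$ distinct members. Inspecting $w$ reveals every $j$ with $u_j=w$, together with its opening. The player wins if more than $d$ indices are revealed.

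**Lemma 4.1 (Most addresses stay hidden).** *Every PPT player wins the address game with negligible probability.*

*Proof.* Split each inspection of $w$ into *probes* $(j,w)$, one for each index $j$ not yet revealed. Let $q_j$ be the number of probes made so far for $j$.

Given the current state, take independent bits $Z_1,\dots,Z_M$ as follows. If $j$ has been revealed, $Z_j=1$. Otherwise $\Pr[Z_j=1]=(q-q_j)/(m-q_j)$. Define the potential
$$\Phi=\Pr\Big[\sum_j Z_j>d\Big].$$
It is computable in polynomial time. It starts at no more than $e^{-s}$ by (1), and it equals $1$ if the player wins.

Consider a probe $(j,w)$, and put $\pi=1/(m-q_j)$. Let $\Phi^+$ and $\Phi^-$ be the potentials after a hit and after a miss. Since
$$\frac{q-q_j}{m-q_j}=\pi+(1-\pi)\frac{q-q_j-1}{m-q_j-1},$$
we have $\Phi=\pi\Phi^++(1-\pi)\Phi^-$. The probe therefore changes the potential by
$$(\mathbf 1[u_j=w]-\pi)(\Phi^+-\Phi^-).$$

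Let $X_j\in[-q,q]$ be the sum of these changes over all probes for $j$. To compute $X_j$, we may stop the game when $j$ is hit. Thus we need $u_j$, but never the opening of commitment $j$.

Replace commitment $j$ by a commitment to a fixed member. By hiding, $\mathbb E[X_j]$ changes only negligibly. In the modified experiment, conditioned on everything seen before a probe for $j$, the address $u_j$ is uniform among the $m-q_j$ members not yet probed for $j$. Every change then has conditional mean zero, so $\mathbb E[X_j]=0$.

Summing over $j$, the expected final potential in the real game is at most $e^{-s}+\mathrm{negl}(\kappa)$. This bounds the winning probability. ∎

### 4.2 From Almost Everywhere to Everywhere

> **Protocol Poll**
>
> Each party enters with a bit. The protocol uses its own batch for the group $[n]$, with empty payloads.
>
> 1. All parties deliver their tickets.
> 2. Each party answers every ticket it kept with its bit.
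>
> A party outputs the majority of the $M$ answers from its addresses. Missing answers count as $0$.

**Lemma 4.2 (Polling over private channels).** *In Models E and S, the following holds except with negligible probability. If the bits entering Poll are $(\gamma/2)$-unanimous for $b$, with the end of the execution as reference time, then every honest party outputs $b$.*

*Proof.* Fix a party $v$. We build a player for the address game. It uses the challenge commitments as $v$'s batch, generates everything else itself, and runs the execution. It quits if $v$ is corrupted.

The player inspects each party when that party is corrupted. At the end of the delivery round it also inspects every crowded party. When an inspection reveals tickets that $v$ has already sent, the player inserts them into the recipient's state, with any answers already due to $v$.

This simulates the adversary's view exactly. A party still uninspected after the delivery round is honest and uncrowded. Tickets from $v$ therefore do not affect how it treats other senders. They affect only its answers to $v$, which the adversary cannot see.

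At the end, if the hypothesis holds for some $b$, the player inspects the honest parties that entered with $1-b$. By (2), it has made at most
$$(1/2-2\gamma)n+\gamma n/4+\gamma n/2\le(1/2-\gamma/2)n$$
inspections. Every uninspected address answers $v$ with $b$. Hence $v$ can output $1-b$ only if the player wins. Apply Lemma 4.1 and take a union bound over $v$. ∎

### 4.3 Public Channels

Over public channels, the adversary sees honest tickets. It might use them to open related commitments of its own and crowd the same recipients. We prevent this with Naor's commitment [Nao91], used equivocally as in [DIO98].

Let $\mathsf{PRG}:\{0,1\}^\kappa\to\mathbb F=\mathrm{GF}(2^{3\kappa})$ be a pseudorandom generator, which exists if one-way functions do [HILL99]. View party names as distinct elements of $\mathbb F$. The common random string consists of uniform $A_{j,i},B_{j,i}\in\mathbb F$ for $j\in[M]$ and $i\in[L]$. Put
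$$R_{v,j,i}=A_{j,i}+vB_{j,i}.$$
Party $v$ commits to the $i$-th bit $\beta$ of its $j$-th address as $\mathsf{PRG}(z)+\beta R_{v,j,i}$, for a fresh seed $z$.

This commitment is perfectly binding unless $R_{v,j,i}$ is a sum of two generator outputs. A uniform field element has that form with probability at most $2^{-\kappa}$.

**Lemma 4.3 (Polling over public channels).** *With these commitments, Lemma 4.2 also holds in Model P.*

*Proof.* Fix $v$. The bad event is that $v$ stays honest, the hypothesis holds for $b$, and $v$ outputs $1-b$. This event is efficiently recognizable.

Consider the following hybrid. For each $(j,i)$, choose seeds $z_0,z_1$ and set $R_{v,j,i}=\mathsf{PRG}(z_0)+\mathsf{PRG}(z_1)$. Choose $B_{j,i}$ uniformly and solve for $A_{j,i}$. Party $v$ posts $\mathsf{PRG}(z_0)$, and it opens this to the address bit $\beta$ by revealing $z_\beta$.

The hybrid is indistinguishable from the real execution. Indeed, given a challenge $y$, choose a seed $z$, set $R_{v,j,i}=\mathsf{PRG}(z)+y$, and commit honestly using $z$. Uniform challenges give the real execution, and pseudorandom challenges give the hybrid.

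In the hybrid, $R_{w,j,i}=R_{v,j,i}+(w-v)B_{j,i}$ is uniform for each $w\ne v$. Except with negligible probability, all other parties' commitments are therefore perfectly binding. Call $w$ *overbooked* if more than $Q-M$ of their posted address commitments have an opening to $w$. As in (2), at most $\gamma n/4$ parties are overbooked. Every crowded party is overbooked.

As long as $v$ is honest, we may sample its addresses just before Poll. At that time, the parties that are corrupt, overbooked, or holding $1-b$ are already determined. They number at most $(1/2-\gamma/2)n$, and every other address answers $b$. By (1), the bad event has negligible probability. A union bound over $v$ completes the proof. ∎

## 5 Agreement without Erasures

### 5.1 Voting within a Group

Fix $\delta\le\gamma/10$ and the corresponding samplers. The following subroutines need no privacy. We treat each list $N(w)$ as a *quorum* with $D$ seats, so each member of $G$ holds $D$ seats in total.

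> **Tally$(G)$.** Each member $u$ has a bit $x_u$.
>
> 1. In each quorum $N(w)$, every seat broadcasts its owner's bit using Fact 3.1. Each seat sets $y_w=1$ if more than half of the resulting bits are $1$, and $y_w=0$ otherwise.
> 2. For each $w\in N(u)$, the seats of $N(w)$ report $y_w$ to $u$, who takes the majority report. The *estimate* $e_u$ is the average of these $D$ bits.
>
> **Update.** Given a *suggestion* $c_u\in\{0,1\}$, member $u$ sets $x_u=\mathbf 1[e_u>\theta(c_u)]$. Here $\theta(0)=2/3$ and $\theta(1)=1/3$.
>
> **Lift$(G',G)$.** Here $G'$ is a child of $G$, and each member of $G'$ has a string of prescribed length. Identify $G$ with $G'\times\{0,1\}$. Member $(w,i)$ receives a string from every seat of the quorum $N(w)$ of $G'$. It adopts the string reported by more than half of the seats, or the zero string if there is none.

In the next two lemmas, we assume that no forgery occurs. The reference time may be any time after the relevant steps are complete.

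Call a quorum *reliable* if more than half of its seats are honest. Let $p$ be the fraction of quorums that are reliable and whose honest seats all obtain $y_w=1$.

**Lemma 5.1 (Voting).** *Let $G$ be a good group of size $m$.*

*(a) All but $2\delta m$ honest members have $|e_u-p|\le3\delta$.*

*(b) If the bits entering Tally are $(\gamma/2)$-unanimous for $b$, then the updated bits are $2\delta$-unanimous for $b$, whatever the suggestions are.*

*(c) Let $p'$ be any number that satisfies the conclusion of (a) in place of $p$. If the suggestions are $\delta$-unanimous for $c$ and $|p'-\theta(c)|>3\delta$, then the updated bits are $3\delta$-unanimous for some bit.*

*Proof.* (a) Apply Fact 3.2 to the corrupt members. Since $\delta<\gamma$, at most $\delta m$ quorums are unreliable. By Fact 3.1, a reliable quorum gives the same majority report to every reader.

Now apply Fact 3.2 to the unreliable quorums and to the reliable quorums with value $1$. For all but $2\delta m$ members $u$, the former make up at most $2\delta$ of $N(u)$, and the latter make up a fraction within $\delta$ of $p$. For such an honest $u$, we get $p-\delta\le e_u\le p+3\delta$.

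(b) At least $(1/2+\gamma/2)m$ members are honest and hold $b$. They hold a majority of the seats in all but $\delta m$ quorums. These quorums are reliable and have value $b$, so $|p-b|\le\delta$. By (a), all but $2\delta m$ honest members have $|e_u-b|\le4\delta<1/3$. They update to $b$ under either threshold.

(c) All but $3\delta m$ honest members use the threshold $\theta(c)$ and have an estimate on the same side of it as $p'$. ∎

**Lemma 5.2 (Lifting).** *If $G'$ is good and $(\gamma/2)$-unanimous for a string $x$, then the strings adopted in Lift$(G',G)$ are $\delta$-unanimous for $x$.*

*Proof.* At least a $1/2+\gamma/2$ fraction of $G'$ is honest and holds $x$. By Fact 3.2, these members hold a majority of the seats in all but $\delta|G'|$ quorums. Each quorum serves two members of $G$. ∎

### 5.2 The Recursive Protocol

In this subsection $\delta=\gamma/10$, so $D$ is a constant.

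> **Protocol King$(G)$**
>
> Each member $u$ starts with a bit $x_u$. If $|G|>1$, do the following for each child $G'$ in turn.
>
> 1. Run Tally$(G)$.
> 2. Run King$(G')$ on the inputs $z_u=\mathbf 1[e_u>1/2]$.
> 3. Run Lift$(G',G)$ on its outputs. Run Update with the adopted bits as suggestions.
>
> Each member outputs $x_u$.

**Theorem 5.3 (Agreement without erasures).** *Assume the signatures and commitments of Section 3. In Model S, King$([n])$ followed by Poll achieves BA against $(1/2-\epsilon)n$ corruptions, with $O(n)$ rounds and $\widetilde O(1)$ bits per party.*

*Proof.* Take the end of the execution as reference time, and assume that no forgery occurs. We prove two statements for every good $G$, by induction on its size.

1. If the inputs are $(\gamma/2)$-unanimous for $b$, the outputs are $3\delta$-unanimous for $b$.
2. For any inputs, the outputs are $3\delta$-unanimous for some bit.

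Both are immediate for singletons. For larger groups, the first follows by applying Lemma 5.1(b) twice.

For the second, note that some child $G'$ is good, and consider its iteration. By induction and Lemma 5.2, the suggestions are $\delta$-unanimous for the bit $c$ on which $G'$ agrees. We claim that $|p-\theta(c)|>3\delta$.

Suppose not. Then all but $2\delta|G|$ honest members have an estimate within $6\delta<1/6$ of $\theta(c)$, and so have $z_u=1-c$. Since $2\delta|G|=4\delta|G'|\le\gamma|G'|/2$, statement 1 implies that $G'$ agrees on $1-c$. This is a contradiction.

By Lemma 5.1(c), $G$ is $3\delta$-unanimous after this iteration. If another iteration follows, Lemma 5.1(b) preserves this. The induction is complete.

The root is good, so Lemma 4.2 gives agreement and validity. The round count satisfies $T(m)=2T(m/2)+O(1)$, so it is $O(n)$. Each party takes part in $O(1)$ calls to Tally and Lift on each of $L$ levels. In Poll it sends $M$ tickets and at most $Q$ answers. ∎

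## 6 Coins from Hidden Holders

The rest of the paper concerns Models E and P.

**Parameter choices.** Let $K=2^k$ be the least power of two with $K\ge L^2s/\gamma^2$. Set
$$W=2K(L+1)+1,\qquad \delta=\frac{\gamma}{10W},\qquad \Delta=\sqrt{Ks}.$$
Then $K$, $W$, and $D$ are $\mathrm{polylog}(\kappa n)$, and
$$s\le\Delta,\qquad L\Delta\le\gamma K.\tag{3}$$
If $n\le K$, all parties can broadcast their inputs using Fact 3.1 and take the majority. We therefore assume $n>K$.

### 6.1 Gossip

Let $G$ be a group of size $m>K$. A *source* has a token. A set of *listeners*, fixed before the gossip starts, can recognize valid copies of it.

> **Gossip**
>
> In round $1$, the source sends the token to $s$ independent uniform members of $G$.
>
> Each listener keeps the first valid copy it receives. In each of rounds $2,\dots,L$, every listener that has a copy sends it to $s$ fresh uniform members.
>
> In Model E, addresses are erased as the messages are sent.

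**Lemma 6.1 (Gossip).** *The following holds except with probability $(L+m)e^{-s/32}$. If the source is honest when it sends, and at least $m/2$ listeners are honest at the end, then all these listeners receive a valid copy.*

*Proof.* Let $i_\tau$ be the number of parties that send the token in round $\tau$ while honest. Fix the execution before that round, and fix all coins other than their $si_\tau$ addresses.

List the members of $G$ in three blocks:

1. the non-listeners and the members already corrupt;
2. the other members corrupted in round $\tau$, in order of corruption;
3. everyone else, in a fixed order.

The *rank* of an address is its position in this list. In Model P, the list does not depend on the addresses. In Model E, the adversary's next choice depends on them only through the messages to members already listed, because senders have erased their addresses.

In both models we can rebuild the list, one position at a time, from the ranks. The map from address vectors to rank vectors is thus injective, and hence a bijection. So the ranks are independent and uniform in $[m]$.

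Under the hypothesis, every member of rank above $m/2$ is a listener that is still honest at the end of round $\tau$. While fewer than $m/4$ such ranks have been hit, each address hits a new one with probability at least $1/4$. For $i_\tau\ge1$, Hoeffding's inequality and $s\ge16$ give
$$\Pr[\mathrm{Bin}(si_\tau,1/4)<2i_\tau]\le e^{-s/32}.$$
Outside events of total probability at most $Le^{-s/32}$, we therefore have $i_{\tau+1}\ge\min(2i_\tau,m/4)$ for all $\tau<L$. Hence $i_L\ge m/4$. The last round then misses any given member with probability at most $e^{-s/4}$. ∎

### 6.2 Dealing and Opening

For each group $G$ with $|G|>K$, each $r\in[4K]$, and each $a\in G$, party $a$ provides a coin $c(G,r,a)$. In the call Open$(G,r)$, each member $u$ has a *label* $a_u$, which names the party whose coin it wants. Members may disagree about the label. A member outputs $0$ if its label is not in $G$, or if it fails to recover the coin.

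> **Coins in Model E**
>
> **Setup.** Each party posts a separate *dealing key* for signatures. There is a separate batch of tickets for every pair $(G,r)$.
>
> **Dealing, in the first round of the execution.** For each $(G,r)$ with $a\in G$, party $a$ chooses a uniform polynomial $f$ of degree at most $d$ over the smallest binary field with more than $M$ elements. We identify $1,\dots,M$ with distinct nonzero field elements. The coin $c(G,r,a)$ is the first bit of $f(0)$.
>
> Share $j$ is $(G,r,a,j,f(j))$, signed with the dealing key. It is sent as the payload of ticket $(a,j)$ in batch $(G,r)$. In the same step, $a$ erases its secret dealing key, polynomials, shares, and tickets for these batches, and all coins used to produce them.
>
> **Open$(G,r)$.** Each member acts as a gossip source for every payload it kept in batch $(G,r)$. Member $u$ listens for the $M$ signed shares of $a_u$. If it receives $d+1$ of them, it interpolates and outputs the coin.

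> **Coins in Model P**
>
> **Open$(G,r)$.** Each member $a$ chooses a fresh bit $c(G,r,a)$, signs it together with $(G,r,a)$, and acts as its gossip source. Member $u$ listens for the token of $a_u$ and outputs its bit.

A party is *sound* if it is honest when it sends its messages in the first round of the execution. In Model P, a sound party is never corrupted.

In Model E, a sound $a\in G$ is *ready* for $(G,r)$ if, when the call starts, at most $d$ of its $M$ addresses in that batch are corrupt or crowded. In Model P, every sound member is ready.

The *history* of a call consists of all random choices and messages before it starts, with one exception in Model E. For sound dealers and calls not yet started, we omit the polynomials and the shares that the adversary has not seen. The history determines readiness, and the histories of successive calls are nested.

**Lemma 6.2 (Coins).**

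*(a) Conditioned on any history in which $a$ is ready for $(G,r)$, the coin $c(G,r,a)$ is uniform.*

*(b) Except with negligible probability, the following holds for all $(G,r)$ and all sound $a\in G$. If $G$ is good at the end of Open$(G,r)$, then $a$ was ready. If moreover the labels were $\delta$-unanimous for $a$, then the outputs are $\delta$-unanimous for $c(G,r,a)$.*

*Proof.* (a) In Model P, the coin is chosen after the history is fixed.

In Model E, fix all randomness except the omitted polynomials. A share that the adversary has not seen has no effect before its call, because the ticket filter ignores the content of payloads. The history is therefore computed through adaptive evaluation queries to these independent polynomials. Given the answers, each polynomial is uniform subject to its own revealed values.

The adversary sees a share only if its address is corrupt. For a ready dealer, at most $d$ values at nonzero points have been revealed. Hence $f(0)$ is uniform.

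(b) We first prove readiness in Model E. Fix $(G,r,a)$. A player for the address game uses the challenge commitments as $a$'s batch $(G,r)$ and runs the execution. It quits if $a$ is not sound.

As in Lemma 4.2, the player inspects members of $G$ as they are corrupted, inspects crowded members after the dealing round, and inserts revealed tickets and their payloads into the recipients' states. It stops when the call starts, or just before a corruption that would make $G$ cease to be good.

Three observations show that the simulation is exact.

- Corrupting $a$ after it has dealt requires no tickets from the player, because $a$ has erased them. A ticket addressed to $a$ itself is handled by inspecting $a$.
- Honest parties discard any additional ticket messages from $a$ in the dealing round. By binding, such a message is valid only at the original address, where the original arrived first.
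- An uninspected member is honest and uncrowded. Holding a share from $a$ does not affect its behavior before the call.

By (2), the player inspects at most $(1/2-\gamma)m+\gamma m/4\le(1/2-\gamma/2)m$ members. If $G$ is good and the sound party $a$ is not ready, the player wins. By Lemma 4.1, this has negligible probability.

Now suppose the labels are $\delta$-unanimous for $a$. At least $(1/2+\gamma-\delta)m\ge m/2$ members are honest listeners for $a$ at the end of the call. In Model E, at least $d+1$ shares were kept by holders that are honest when the call starts. By Lemma 6.1, every honest listener receives these shares.

The adversary never obtains $a$'s secret dealing key. Unless there is a forgery, every accepted share lies on $f$, and every honest listener recovers the coin. In Model P, the same argument applies to the single signed token. A union bound over $(G,r,a)$ finishes the proof. ∎

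## 7 Agreement in Polylogarithmically Many Rounds

### 7.1 Protocol

Each group of size at least $K$ produces a list of $K$ labels, encoded as $L$-bit strings. Repetitions are allowed. A group of size $K$ lists its own members.

> **Protocol Tournament**
>
> In Model E, first deal all coins. Then process the groups of size greater than $K$, level by level, with the groups on one level running in parallel. The *stage* of a group $G$ is as follows.
>
> 1. **Collect.** Lift the lists of both children. Member $u$ obtains labels $a_{u,1},\dots,a_{u,2K}$, one for each *slot* $r\in[2K]$.
> 2. **Assign bins.** For $r=1,\dots,2K$, run Open$(G,r)$ with labels $a_{u,r}$. The output is $u$'s *bin* for slot $r$.
> 3. **Agree.** Each member forms a $W$-bit table containing its labels, its bins, and its BA input. We call the last coordinate the *vote*. For $r=1,\dots,2K$:
>    - Run Tally$(G)$ on every coordinate of the table, in parallel.
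>    - Then run Open$(G,2K+r)$ with the labels $a_{u,r}$ from step 1.
>    - Run Update on every coordinate, with the opened bit as suggestion.
> 4. **Select.** Each member finds the bin that has fewer slots in its final table, choosing bin $0$ in a tie. Its new list consists of the labels in that bin, padded to length $K$ with a fixed label.
>
> Finally, run Poll on the votes produced by the root's stage.

**Intuition.** The labels that compete in a stage also supply the coins used to decide that stage. The adversary may take over whole groups and destroy their lists. However, a constant fraction of the leaves have only good ancestors. Along their paths, sound labels split almost evenly between the two bins, so enough of them reach the root.

**Efficiency.** Each stage takes $O(K(L+D))$ rounds, and there are at most $L$ levels. In one call to Open, a party sends at most $(Q+ML)s$ tokens and keeps at most $M$. It takes part in $O(LK)$ batches, $O(LK)$ calls to Open, $O(LKW)$ calls to Tally, and $O(L)$ calls to Lift. Its communication and its public key therefore have $\widetilde O(1)$ bits.

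**Theorem 7.1 (Fast balanced agreement).** *Tournament achieves BA against $(1/2-\epsilon)n$ corruptions, with $\mathrm{polylog}(\kappa n)$ rounds and $\widetilde O(1)$ bits per party, in each of the following settings:*

- *Model E, assuming injective one-way functions;*
- *Model E or Model P, assuming one-way functions and a common random string.*

### 7.2 Proof of Theorem 7.1

**Proof roadmap.** We first show that a good group with enough sound labels agrees on its table and retains about half of those labels. We then count how many sound labels reach the root.

Call slot $r$ of $G$ *live* if, at the end of step 1, $G$ is good and its labels for that slot are $\delta$-unanimous for a sound party $a_r\in G$. Let $\lambda(G)$ be the number of live slots. The live slots and their labels are determined by the history of Open$(G,1)$.

Suppose that at the end of its stage, $G$ is good and $(\gamma/2)$-unanimous for some list. Then let $h(G)$ be the number of entries of that list that are sound members of $G$. Otherwise let $h(G)=0$. For groups of size $K$, we use the end of the first round as the reference time.

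**Lemma 7.2 (One stage).** *Except with negligible probability, the following holds for every $G$ with $|G|>K$ that is good at the end of the execution and has $\lambda(G)\ge s$. At the end of its stage, the votes are $3\delta$-unanimous, and*
$$h(G)\ge\lambda(G)/2-\Delta .$$

*Proof.* Fix $G$. We define two failure events and bound their probabilities, without conditioning on future corruptions.

*Unbalanced bins.* For $r\in[2K]$, let $Y_r=2c(G,r,a_r)-1$ if slot $r$ is live and $a_r$ is ready for $(G,r)$. Otherwise let $Y_r=0$. By Lemma 6.2(a), the $Y_r$ are martingale differences. Azuma's inequality gives
$$\Pr\Big[\Big|\sum_rY_r\Big|>2\Delta\Big]\le2e^{-\Delta^2/K}=2e^{-s}.$$

*Unlucky thresholds.* Fix a coordinate of the table. Call iteration $r$ of step 3 a *trial* if slot $r$ is live and $a_r$ is ready for $(G,2K+r)$. Let $p_r$ be the number $p$ for that iteration's Tally, with the end of the Tally as reference time. The trial *succeeds* if
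$$|p_r-\theta(c(G,2K+r,a_r))|>3\delta .$$
The history of Open$(G,2K+r)$ determines $p_r$, and it determines whether the iteration is a trial. The thresholds differ by $1/3>6\delta$, so at least one value of the coin gives success. By Lemma 6.2(a), each trial succeeds with conditional probability at least $1/2$. The probability that there are at least $s$ trials and all of them fail is thus at most $2^{-s}$.

Exclude these events for all groups and coordinates. Also exclude forgeries and the failure of Lemma 6.2(b). The total excluded probability is negligible.

Now let $G$ satisfy the hypothesis, and take the end of its stage as reference time. Every live label is ready for both of its calls, so each coordinate has a successful trial. The conclusion of Lemma 5.1(a) for $p_r$ persists to our later reference time. By Lemmas 6.2(b) and 5.1(c), the coordinate is $3\delta$-unanimous after that trial. By Lemma 5.1(b), it remains so. In particular, the final votes are $3\delta$-unanimous.

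Since $3W\delta\le\gamma/2$, the group is $(\gamma/2)$-unanimous for a single final table, and hence for a single list.

For a live slot $r$, the corresponding coordinates enter step 3 being $\delta$-unanimous for the label $a_r$ and the bin $c(G,r,a_r)$. By Lemma 5.1(b), the final table contains these values. Since $|\sum_rY_r|\le2\Delta$, each bin contains at least $\lambda(G)/2-\Delta$ live slots. This includes the selected bin. ∎

From now on, assume the conclusion of Lemma 7.2 and that no forgery occurs.

**Lemma 7.3 (Sound labels reach the root).** $\lambda([n])\ge s$.

*Proof.* In this proof, "good" means good at the end of the execution. Let $\varphi(G)$ be the fraction of members $u\in G$ such that every group $H$ with $u\in H\subseteq G$ is good. This includes $H=\{u\}$, so such members are sound.

We claim that every group of size $2^\ell\ge K$ satisfies
$$h(G)\ge K\varphi(G)-(\ell-k)\Delta.\tag{4}$$
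If $G$ is not good, then $\varphi(G)=0$ and (4) is trivial. If $G$ is good and $\ell=k$, then (4) holds because $G$ lists its own members.

Let $G$ be good with $\ell>k$, and assume (4) for its children $G_0$ and $G_1$. Then $\varphi(G)=(\varphi(G_0)+\varphi(G_1))/2$. By Lemma 5.2, a good child $G_i$ contributes at least $h(G_i)$ live slots. For a child that is not good, the right side of (4) is at most zero. Therefore
$$\lambda(G)\ge2K\varphi(G)-2(\ell-1-k)\Delta.\tag{5}$$
If $\lambda(G)\ge s$, Lemma 7.2 gives $h(G)\ge\lambda(G)/2-\Delta$. If $\lambda(G)<s$, the same inequality holds because its right side is negative by (3). Together with (5), this proves (4).

It remains to bound $\varphi([n])$. The maximal groups that are not good are disjoint, and they cover a $1-\varphi([n])$ fraction of the parties. Counting the corruptions inside them gives
$$(1-\varphi([n]))(1/2-\gamma)\le1/2-2\gamma .$$
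Hence $\varphi([n])\ge2\gamma$. The root is good, so (5) and (3) give
$$\lambda([n])\ge4\gamma K-2L\Delta\ge2\gamma K\ge s.\qquad∎$$

**Completing the proof of Theorem 7.1.** By Lemmas 7.2 and 7.3, the root's votes are $3\delta$-unanimous for some bit. Every honest party outputs that bit, by Lemma 4.2 in Model E and Lemma 4.3 in Model P. This proves agreement.

For validity, suppose all parties that are never corrupted have input $b$. Take the end of the execution as reference time. The root's votes start out $0$-unanimous for $b$. By Lemma 5.1(b), they are $2\delta$-unanimous for $b$ after every iteration. Poll therefore returns $b$. ∎

### 7.3 Broadcast

In broadcast, a designated sender has a bit. The honest parties must agree, and they must output the sender's bit if the sender is never corrupted.

**Corollary 7.4 (Balanced broadcast).** *Broadcast is achievable in the settings of Theorem 7.1, with the same resilience and the same asymptotic costs.*

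*Proof.* For $n\le K$, use Fact 3.1. Otherwise, the sender signs its bit and gossips it in $[n]$, with every party listening. Each party then runs Tournament on the first validly signed bit it received, or on $0$ if it received none.

Agreement follows from Theorem 7.1. If the sender is never corrupted, Lemma 6.1 and unforgeability give all honest parties its bit as input. Validity of BA then applies. ∎
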